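\documentclass{amsart}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conv}[theorem]{Convention}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\GC}{\mathit{GC}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Lift}{Lift}
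\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SP}{SP}

\title{An Invariant Stable Homotopy Type for the Full Grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manolescu and Sarkar refined grid homology to a filtered spectrum by discarding the domains that cover one of the $O$ markings, and they conjectured that their spectrum is a link invariant. For the full grid, Tao constructed framed $1$-flow categories, which record a second Steenrod square. We construct a filtered spectrum for the full grid and prove that it depends only on the link. We also prove the conjecture of Manolescu and Sarkar. Both results come from a rigidity property of the grid complex with one variable for each square: its lifts to the sphere spectrum are classified by oriented stable spherical fibrations over $\CP^\infty$.
\end{abstract}

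\maketitle

\section{Introduction}

The knot and link Floer homology of \cite{OS1}, \cite{Ra} and \cite{OS2} can be computed by counting rectangles in a grid diagram; see \cite{MOS}, \cite{MOST} and \cite{OSS}. A grid diagram $\G$ of index $n$ carries markings $O_1,\dots,O_n$ and $n$ markings labelled $X$. These determine an oriented link $L\subset S^3$, whose components we number $1,\dots,\ell$. The full grid complex $\GC^+(\G)$ counts all rectangles. It records $O_j$ by a variable $U_j$, and the $X$ markings by a $\Z^\ell$-filtration. Smaller versions, such as the hat version, are obtained by blocking some of the $O$ markings.

Cohen, Jones and Segal \cite{CJS} asked when a Floer complex is the cellular chain complex of a spectrum. Such spectra exist in Seiberg-Witten theory \cite{Man} and in Khovanov homology \cite{LS}. For the grid complex with $O_1$ blocked, Manolescu and Sarkar \cite{MS} constructed a filtered spectrum and showed that it depends only on the pair $(\G,O_1)$. They left two problems open in \cite[Section 1.3]{MS}. They conjectured that their spectrum is a link invariant, and they expected the full grid complex to have a refinement as well.

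Their construction needs a certain obstruction complex to be acyclic, and Tao \cite{T1} showed that this fails for the full grid. The closest earlier work to ours is \cite{T2}. There Tao studies the lowest-dimensional moduli spaces of the full grid and obtains framed $1$-flow categories in the sense of \cite{LOS}, with an algorithm for the resulting operations $Sq^2$. That paper leaves the stable homotopy type open and does not treat grid moves.

We solve both problems. A \emph{filtered spectrum} will be a diagram of spectra $\F_h$ indexed by the poset $\Z^\ell$. For filtered CW spectra, equivalence of diagrams is the same as filtered stable homotopy equivalence.

\begin{theorem}\label{exist}
For every grid diagram $\G$ there is a filtered CW spectrum $\X^+(\G)$ whose cellular chain complex is the full grid complex $\GC^+(\G)$. Without its filtration, it is a suspension of $\CP^\infty_+$.
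\end{theorem}

\begin{theorem}\label{invariant}
The filtered stable homotopy type of $\X^+(\G)$ depends only on $L$.
\end{theorem}

Thus all stable cohomology operations, at all primes, act on the cohomology of the filtration levels of $\GC^+$ and of their quotients, and the resulting modules are link invariants.

\begin{theorem}\label{msconj}
The Manolescu-Sarkar conjecture holds: the filtered stable homotopy type of their spectrum depends only on $L$ and on the component containing $O_1$. The hat version of their spectrum depends only on $L$.
\end{theorem}

All of these spectra are extracted from one invariant, a spectrum with an action of the monoid $\coprod_k\Sym^k(L)$; see Theorem \ref{master}. On the full grid, $U$ behaves like the Euler class of a circle action.

\begin{theorem}\label{cartan}
Let $U^*$ be the endomorphism of $H^*(\F_h\X^+(\G);\Z/2)$ dual to any of the $U_j$. Then
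\[Sq^k(U^*z)=U^*Sq^k(z)+(U^*)^2Sq^{k-2}(z).\]
\end{theorem}

The proofs construct no moduli spaces. We put a variable in every square of the grid. Koszul duality turns the resulting curved complex into a module $N$ over the chains on a topological monoid. The endomorphism complex of $N$ is dual to the complex of positive domains of \cite{MS} and \cite{T1}, and its cohomology, a polynomial ring, contains the obstructions to lifting $N$ to spectra. Inverting the variables leaves this cohomology unchanged, but turns $N$ into the constant local system $\Z$ on $\CP^\infty$. That local system has an evident lift, so $N$ has one too. The same argument gives a uniqueness statement, from which we deduce both invariance and the comparison with \cite{MS}.

\begin{remark}
By Theorem \ref{cartan}, our $Sq^2$ need not commute with $U$. Already for the unknot it differs from both operations computed in \cite[Section 10]{T2}, so our spectrum does not extend those particular $1$-flow categories; see Section 9. We give no algorithm for the operations. We also do not claim that our equivalences are canonical, or that those of Theorem \ref{msconj} commute with the self-maps $U_j$ of \cite{MS}.
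\end{remark}

\textbf{Organization of the paper.} In Section 2, we define the curved grid complex. \\
In Section 3, we compute the cohomology of several complexes of domains. \\
In Section 4, we convert curved complexes into modules over monoids. \\
In Section 5, we follow these modules through commutations and stabilizations. \\
In Section 6, we classify their lifts to spectra. \\
In Section 7, we prove Theorems \ref{exist} and \ref{invariant}. \\
In Section 8, we recover the Manolescu-Sarkar spectrum and prove Theorem \ref{msconj}. \\
In Section 9, we prove Theorem \ref{cartan} and work out the unknot.

\section{Grid Complexes}

We use the following standard material, which can be found in \cite{MOST}, \cite{OSS} and \cite[Section 2]{MS}.

\begin{itemize}
\item Grids are toroidal, of index $n\geq2$. The row and the column through $O_j$ are $H_j$ and $V_j$. A generator is a set of $n$ lattice points, one on each horizontal and each vertical circle.

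\item A domain $D\in\mathscr D(x,y)$ is an integer combination of squares obeying the \emph{corner rule}: at each lattice point, the coefficients to the northeast and southwest, minus the other two, add up to the multiplicity of that point in $x-y$. Concatenation is written $*$, and $\OO(D)\in\Z^n$ lists the coefficients at the $O$ markings. Two domains from $x$ to $y$ differ by a periodic domain, that is, a combination of rows and columns.

\item The index $\mu(D)$ is the sum, over the points of $x$ and of $y$, of the average of the four adjacent coefficients. It is additive. A positive domain (one without negative coefficients) of index $k$ is a concatenation of $k$ rectangles; our rectangles are always empty. A positive domain of index $2$ has one such decomposition if it is a row or a column, and two otherwise.

\item A sign assignment gives each rectangle a sign $s(R)$. The product of signs must be $1$ for a row, $-1$ for a column, and opposite for the two decompositions of any other positive domain of index $2$. Sign assignments exist and are unique up to changing the signs of generators \cite[Theorem 4.2]{MOST}. We fix one.

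\item The complex $\GC^+$ has a $\Z$-basis $U^{-k}x$ with $k\in\N^n$. Its differential is $\partial(U^{-k}x)=\sum s(R)U^{\OO(R)-k}y$, summed over rectangles $R$ from $x$ to any $y$, where terms with a positive exponent are dropped. It is filtered by the Alexander multigrading $A$. Here $A_i(x)-A_i(y)$ is the number of $X$ markings minus the number of $O$ markings of the $i$th component in a domain from $x$ to $y$, and $U_j$ lowers $A_i$ by one if $O_j$ lies on that component.

\item For $T\subset\{1,\dots,n\}$, the subcomplex $\GC^+_T$ is defined by $k_j=0$ for $j\in T$. Manolescu and Sarkar use $T=\{1\}$. The hat version takes one marking on each component.
\end{itemize}

We will keep track of every square. The differential then no longer squares to zero, as in the curved link Floer complexes of \cite{Ze}.

\begin{definition}
A coefficient system consists of finite sets $Z$ and $J$, elements $h_j,v_j\in\N^Z$ for $j\in J$, and a quotient $G$ of $\Z^Z$ in which $h_j=v_j$ for all $j$. Put
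\[B=\Z[a_z:z\in Z],\qquad W=\sum_{j\in J}U_j(a^{h_j}-a^{v_j}).\]
We give $a^m$ weight $m\in G$ and degree $0$, and we give $U_j$ weight $-h_j$ and degree $-2$.

Let $F$ be a free abelian group, graded by weight and degree, which is bounded below and of finite rank in each degree. Let $C$ be spanned by the homogeneous formal sums $\sum_{k\in\N^J}U^kc_k$ with $c_k\in B\otimes F$. A curved complex on $F$ is a continuous $B[U]$-linear map $\partial:C\to C$ of weight $0$ and degree $-1$ with $\partial^2=W$. It is finite if $F$ has finite rank, in which case all the sums are finite.
\end{definition}

Linear maps between two curved complexes form an ordinary complex, with $\delta f=\partial f-(-1)^{|f|}f\partial$. The symbols $\Hom$, $\End$ and $\RHom$ will refer to maps of weight $0$. For $T\subset J$, setting $U_j=0$ for $j\in T$ gives a curved complex $C/U_T$. Its coefficient system has index set $J\setminus T$ and the same group $G$.

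\begin{definition}
Let $Z$ be a set of squares of $\G$ and $J=\{1,\dots,n\}$. Let $h_j,v_j$ be the restrictions of $H_j,V_j$ to $Z$, and let $G=\Z^Z/\langle h_j-v_j\rangle$. The curved complex $C_Z(\G)$ is free on the generators of $\G$, with
\[\partial x=\sum_y\ \sum_{\text{rectangles }R\in\mathscr D(x,y)}s(R)\,a^RU^{\OO(R)}y,\]
where $a_z=1$ for $z\notin Z$. When $Z$ is the set of all squares we write $C(\G)$.
\end{definition}

The identity $\partial^2=W$ follows from the definition of a sign assignment. We grade the generators so that, for every $D\in\mathscr D(x,y)$,
\begin{equation}\label{grading}
a^DU^{\OO(D)}y\ \text{ has the same weight as $x$, and has degree }\deg x-\mu(D).
\end{equation}
This is consistent because $a^{H_j}U_j$ and $a^{V_j}U_j$ have weight $0$ and degree $-2$. Distinct generators of $C(\G)$ have distinct weights, since no domain between them is periodic.

\begin{conv}
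Condition \eqref{grading} fixes the bigrading only up to an overall shift. Equivalences are understood up to such a shift until we normalize it in Section 7.
\end{conv}

\section{The Complex of Positive Domains}

Let $\mathcal E$ be the cochain complex with a basis element of degree $\mu(D)$ for each triple $(x,y,D)$ with $D\in\mathscr D(x,y)$, and with differential
\[\delta D=\sum_Rs(R)\,D*R-(-1)^{\mu(D)}\sum_Rs(R)\,R*D.\]
Let $E_Z\subset\mathcal E$ be spanned by the domains that are nonnegative on $Z$. We write $E$ when $Z$ consists of all squares, and $E^\infty$ when $Z$ consists of the $O$ squares.

Suppose $Z$ contains the $O$ squares. By \eqref{grading}, the map $x\mapsto a^mU^ky$ has weight $0$ exactly when $m$ is the restriction to $Z$ of some $D\in\mathscr D(x,y)$ with $\OO(D)=k$. So if no nonzero periodic domain vanishes on $Z$, then
\begin{equation}\label{ends}
\End(C_Z(\G))=E_Z,\qquad\End(C_Z(\G)[a^{-1}])=E^\infty,
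\end{equation}
where $[a^{-1}]$ means that all the $a_z$ are inverted.

\begin{lemma}\label{step}
Let $P$ and $P'$ be adjacent rows, or adjacent columns. Suppose a domain is larger on some square of $P$ than on the neighboring square of $P'$. Then on every square of $P$ it is at least as large as on the neighboring square of $P'$.
\end{lemma}

\begin{proof}
By the corner rule, the difference across the common circle changes only at one point of $x$ and one point of $y$, by $\pm1$ and $\mp1$. So it takes at most two consecutive values.
\end{proof}

Fix a row or column $P$ and a square $e$ of $P$. For a generator $x$, there is a unique generator $\iota x$ such that $P$ is the union of a rectangle from $x$ to $\iota x$ and a rectangle from $\iota x$ to $x$. Let $R_x$ be the one that misses $e$. For $D\in\mathscr D(x,y)$, let $\iota D=D\pm R_x$ be the resulting domain in $\mathscr D(\iota x,y)$. The involution $\iota$ changes coefficients only on $P\setminus e$.

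\begin{lemma}\label{cancel}
Let $\mathcal S$ be a set of domains, finite in each index, which spans a subquotient of $\mathcal E$. If all of them have the same coefficient at $e$ and $\iota\mathcal S=\mathcal S$, then the subquotient is acyclic.
\end{lemma}

\begin{proof}
Filter by the sum of the coefficients outside $P$. The remaining differential can only attach $R_x$ at the start of a domain or $R_y$ at its end. Filter further by whether $R_y$ starts or ends at $y$, which removes the second kind of term. What remains matches $D$ with $\iota D$, with coefficient $\pm1$.
\end{proof}

Let $u=a^{V_1}U_1$, which acts on $\mathcal E$ by adding $V_1$. Let $\widehat E=\End(C(\G)/U_1)$. Up to duality, the next result is due to Manolescu and Sarkar \cite[Proposition 3.4]{MS} for $\widehat E$, and to Tao \cite{T1} for $E$. We include a short proof based on their filtrations.

\begin{prop}\label{positive}
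The complexes $E/uE$ and $\widehat E$ have cohomology $\Z$, generated by the identity. Consequently $H^*(E)=\Z[u]$.
\end{prop}

\begin{proof}
A basis of $E/uE$ is given by the positive domains that vanish somewhere on $V_1$, and a basis of $\widehat E$ by those that vanish at $O_1$. In both cases, filter by the vector of coefficients on $V_1$. If this vector is nonzero then it is not constant, so it increases from some row $P'$ to an adjacent row $P$. By Lemma \ref{step}, for domains with this vector, positivity on $P$ follows from positivity on $P'$. So Lemma \ref{cancel} applies with $e=P\cap V_1$, and only domains vanishing on $V_1$ contribute. Repeating the argument with the vector on $H_1$, we are left with the domains that vanish on $H_1\cup V_1$.

Cut the torus along $H_1\cup V_1$ and regard generators as permutations. Put $r_x(i,j)=\#\{k\leq i:x(k)\leq j\}$. The only remaining domain from $x$ to $y$ has coefficient $r_x(i,j)-r_y(i,j)$ on the square with lower left corner $(i,j)$. Filtering by $\sum r_y(i,j)$, we may fix $y$. Every $x$ satisfies
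\[r_x(i,j)\geq\max\{r_x(i-1,j),\ r_x(i+1,j)-1\}.\]
If $y(i)>y(i+1)$, then $y$ satisfies this with equality for all $j$. Positivity on the $i$th column then follows from positivity on its two neighbors, and Lemma \ref{cancel} applies to that column, with $e$ in $H_1$. If there is no such $i$, then $y$ is the identity permutation, and $r_x\geq r_y$ forces $x=y$.

So the cohomology is $\Z$, in degree $0$. There are no cochains of negative degree and the identity is a primitive cocycle, so it is a generator. The last claim follows from the long exact sequence for multiplication by $u$.
\end{proof}

Two adjacent columns admit a \emph{commutation} if their four markings lie in different rows and the rows split into cyclic intervals $I_l$ and $I_r$, containing the markings of the left and the right column respectively. The corresponding \emph{commutation set} $Z$ consists of the left column in the rows $I_l$, the right column in the rows $I_r$, and all other columns. It contains every marking and omits exactly one square of each row. Commutations of rows are defined symmetrically.

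\begin{prop}\label{relax}
If $Z$ is a commutation set, then no nonzero periodic domain vanishes on $Z$, and $E\to E_Z$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
We treat columns. Call $j$ ordinary if $V_j$ is not one of the two columns being commuted. A periodic domain vanishing at the $O$ markings has the form $\sum c_j(H_j-V_j)$. Suppose it is nonnegative on $Z$. Then $c_i\geq c_j$ for all $i$ and all ordinary $j$. If $j$ is not ordinary, the $X$ in $V_j$ lies in a row $H_i$ with $i$ ordinary, so $c_i\geq c_j$. Hence all the $c_j$ are equal and the domain is zero. This proves the first claim. It also shows that $E_Z$ has finite rank in each degree: by \eqref{grading} the index bounds $\OO(D)$, and for fixed $x$, $y$ and $\OO(D)$ the domains lie in a bounded polyhedron.

Let $Z'$ be the union of $Z$ and the right column. Each of $E_{Z'}/E$ and $E_Z/E_{Z'}$ has a basis of domains that are negative somewhere on one column $V$, the left and the right column respectively. Filter by the vector of coefficients on $V$. It is nonnegative at the markings, so it increases from some row $P'$ where it is negative to an adjacent row $P$. The square $P'\cap V$ is not in $Z$, so every other square of $P'$ is. By Lemma \ref{step}, the conditions imposed on $P\setminus V$ hold automatically. Lemma \ref{cancel} applies with $e=P\cap V$, so both quotients are acyclic.
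\end{proof}

\section{Modules over Monoids}

Fix a coefficient system. Let $\M$ be the topological commutative monoid obtained from $\N^Z$ by freely adjoining a path $\gamma_j$ from $v_j$ to $h_j$ for each $j\in J$. Its points are formal sums of elements of $Z$ and interior points of the paths, and it is graded by $G$. Its algebraic model is the Koszul algebra $\Lambda$. This is the exterior algebra over $B$ on generators $\epsilon_j$ of weight $h_j$ and degree $1$, with
\[d\epsilon_j=a^{h_j}-a^{v_j}.\]

\begin{lemma}\label{chains}
Sending $\epsilon_j$ to $\gamma_j$ defines a quasi-isomorphism of dg algebras from $\Lambda$ to the normalized singular chains on $\M$.
\end{lemma}

\begin{proof}
The shuffle product is graded commutative and $\gamma_j^2=0$, so the map is defined. Filter $\M$ by the number of interior points. The quotients are wedges, over $\N^Z$ and over $k\in\N^J$, of smash products of the one-point compactifications of $\Sym^{k_j}(0,1)$. Such a factor is $S^0$ for $k_j=0$, is $S^1$ for $k_j=1$, and is contractible otherwise. So the map is a quasi-isomorphism on associated graded complexes.
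\end{proof}

Let $\I$ be the topological category with object set $G$ whose morphisms from $g$ to $g'$ are the elements of $\M$ of weight $g'-g$.

\begin{definition}
An $\M$-spectrum is a functor of $\infty$-categories from $\I$ to spectra whose values are uniformly bounded below. Equivalently, it is a bounded below $G$-graded module over $\Sph[\M]=\Sigma^\infty_+\M$.
\end{definition}

By Lemma \ref{chains} and \cite{Shi}, the chains $\Z\otimes\X$ of an $\M$-spectrum form an object of the derived category of $G$-graded dg $\Lambda$-modules.

A \emph{map of coefficient systems} is a homomorphism $f:\N^Z\to\N^{Z'}$ which descends to $G\to G'$, takes $(h_j,v_j)$ to $(h'_j,v'_j)$ for $j\in J\cap J'$, and has $f(h_j)=f(v_j)$ for $j\in J\setminus J'$. It induces compatible maps $\M\to\M'$ and $\Lambda\to\Lambda'$; for $j\notin J'$, these send $\gamma_j$ to a constant path and $\epsilon_j$ to $0$. We write $f_!$ for left Kan extension along $\I\to\I'$. On chains it is the derived tensor product with $\Lambda'$.

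For $T\subset J$, we write $\M_T$, $\I_T$ and $\Lambda_T$ for the result of omitting the indices in $T$ while keeping $G$. A superscript $\infty$ means that $\N^Z$ has been replaced by $\Z^Z$, or that a module has been extended to this localization. Everything in this section applies to the localizations as well.

The next construction is a form of the one of Shamash \cite{Sha} and Eisenbud \cite{Ei}.

\begin{definition}
Let $C$ be a curved complex on $F$. Then $K(C)$ is the free $\Lambda$-module on $\bigoplus_{k\in\N^J}U^{-k}F$, with differential given on generators by
\[dz=\partial z-\sum_j\epsilon_jU_jz.\]
Terms with a positive exponent are dropped. We put $N(\G)=K(C(\G))$ and $N_Z(\G)=K(C_Z(\G))$.
\end{definition}

We have $d^2=\partial^2-W=0$. The construction $K$ is a dg functor. The module $K(C)$ is bounded below and semi-free, so it computes derived tensor products and $\RHom$.

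\begin{lemma}\label{koszul}
\begin{enumerate}
\item The inclusion $K(C/U_T)\to K(C)$ is a quasi-isomorphism of $\Lambda_T$-modules.
\item If $C$ is finite, then $\End(C)\to\RHom_\Lambda(K(C),K(C))$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Filter $K(C)$ by the number of factors $\epsilon_j$ and $U_j^{-1}$ with $j\in T$. The associated graded complex is the tensor product of $K(C/U_T)$ with one complex for each $j\in T$. That complex is spanned by the $U_j^{-k}$ and $\epsilon_jU_j^{-k}$, with differential $-\epsilon_jU_j$. It is the sum of $\Z\cdot1$ and a contractible complex.

(2) Write $\overline C=C/U_J$. Filter $\End(C)$ by the total power of $U$. Filter $\Hom_\Lambda(K(C),K(C))$ by the subcomplexes of maps that vanish on $U^{-k}F$ for $|k|<p$. Both filtrations are complete. For each $k$, the associated graded map is a shift of $\Hom_B(\overline C,\overline C)\to\Hom_B(\overline C,K(C))$, taken in the appropriate weight. This is a quasi-isomorphism by (1), because $\overline C$ is a finite free complex over $B$.
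\end{proof}

\section{Grid Moves}

Two grid diagrams of the same link are related by commutations, and by stabilizations and destabilizations at $X$ markings; see \cite{Cr} and \cite[Sections 3.1--3.2]{OSS}. If a square carries both an $X$ and an $O$, as is allowed in \cite{MS}, one first stabilizes there.

We need versions of the chain-level arguments of \cite{MOST} that retain almost all the variables. The maps $\phi$ and $\chi$ below play the roles of the pentagon and hexagon maps of that paper.

\begin{prop}\label{commute}
Let $\G'$ be obtained from $\G$ by a commutation, and identify the commutation set $Z$ with its image in $\G'$. Then $N_Z(\G)\simeq N_Z(\G')$.
\end{prop}

\begin{proof}
We treat columns; for rows, only the sign of $\delta\Xi$ below changes. The two coefficient systems agree. Draw both diagrams on the same torus, with the same generators and signs. Number the rows upwards so that $I_r=\{1,\dots,k\}$. Let $m_j$ be the variable of the square of $Z$ lying in row $j$ of the two columns, multiplied by $U_i$ if that square contains $O_i$. The monomials
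\[q=m_1\cdots m_k,\qquad p=m_{k+1}\cdots m_n\]
are coprime and have the same bidegree. Write $w(R)$ and $w'(R)$ for the monomials that a rectangle $R$ contributes to the differentials of $C_Z(\G)$ and $C_Z(\G')$.

The point of $x$ on the circle between the two columns lies at the top of some row $i=i(x)$. Define
\[\alpha(x)=\begin{cases}m_{i+1}\cdots m_k&i\leq k,\\ m_{k+1}\cdots m_i&i>k,\end{cases}\qquad
\alpha'(x)=\begin{cases}m_1\cdots m_i&i\leq k,\\ m_{i+1}\cdots m_n&i>k.\end{cases}\]
Then $\alpha(x)\alpha'(x)\in\{p,q\}$. We regard these as diagonal maps $\alpha:C_Z(\G)\to C_Z(\G')$ and $\alpha':C_Z(\G')\to C_Z(\G)$.

For a rectangle $R$ from $x$ to $y$, let $d_j$ be its coefficient in the left column minus its coefficient in the right column, in row $j$. Put $\xi(R)=d_1\in\{0,\pm1\}$. The corner rule gives $d_j=\xi(R)-[i(x)<j]+[i(y)<j]$, where a bracket is $1$ or $0$ according to whether its condition holds. Since $w'(R)/w(R)=\prod_{j\leq k}m_j^{d_j}\prod_{j>k}m_j^{-d_j}$, we get
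\begin{equation}\label{gauge}
w'(R)\alpha(x)=(q/p)^{\xi(R)}w(R)\alpha(y).
\end{equation}
In particular $\alpha$ is homogeneous, and we shift gradings so that it has bidegree zero.

Put $c_R=p$ if $\xi(R)=1$ and $c_R=q$ if $\xi(R)=-1$. By \eqref{gauge}, $c_R$ divides $w(R)\alpha(y)$, and $\delta\alpha=(q-p)\phi$, where
\[\phi(x)=\sum_{\xi(R)\neq0}\xi(R)s(R)\frac{w(R)\alpha(y)}{c_R}\,y.\]
Exchanging the two diagrams, and renumbering the rows from $k+1$, exchanges $\alpha$ with $\alpha'$ and $p$ with $q$. So $\delta\alpha'=(q-p)\psi$ for some $\psi$. Since $\delta^2=0$, both $\phi$ and $\psi$ are cocycles.

Let $\Xi(x)=\sum\xi(R)s(R)w(R)y$. As $\xi$ is additive, the terms of $\delta\Xi$ cancel in pairs just as in $\partial^2$, except for those coming from rows and columns. Of these, only the two commuted columns have $\xi\neq0$, and they give $\delta\Xi=q-p$. The contribution of $R$ to $\alpha'\phi-\Xi$ is the polynomial
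\[\xi(R)s(R)w(R)\big(\alpha'(y)\alpha(y)-c_R\big)/c_R,\]
which is divisible by $q-p$. Write $\alpha'\phi-\Xi=(q-p)\chi$. Applying $\delta$ and dividing by $q-p$ gives $\psi\phi-1=\delta\chi$. By symmetry, $\phi\psi$ is also homotopic to $1$. Now apply $K$.
\end{proof}

For stabilization, we first show that $N(\G)$ is determined by the bidegrees of its generators.

\begin{lemma}\label{recognize}
Let $C'$ be a curved complex on $F$ with the same coefficient system as $C(\G)$. Let $\partial_0$ be the differential on $F$ obtained by setting all variables to zero. If $H(F,\partial_0)$ is free, with a basis in the same bidegrees as the generators of $\G$, then $K(C')\simeq N(\G)$.
\end{lemma}

\begin{proof}
Choose a bigraded splitting $F=F_0\oplus F_1\oplus\partial_0F_1$, where $F_0$ represents the homology and $\partial_0$ is injective on $F_1$. Consider the linear endomorphism of $C'$ that fixes $F_0\oplus F_1$ and sends $\partial_0z$ to $\partial z$ for $z\in F_1$. It has the form $1+\nu$, where $\nu$ preserves bidegrees and raises polynomial degree. Modulo any power of the ideal $(U_1,\dots,U_n)$, each bidegree of $C'$ has finite rank, because the weight of $a^m$ determines $|m|$. So $1+\nu$ is invertible by a geometric series.

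It follows that $F_1$ and $\partial F_1$ freely generate a summand of the module $C'$. This summand is preserved by $\partial$, and is contracted by $\partial z\mapsto z$, $z\mapsto0$. Passing to the quotient does not change $K(C')$ up to quasi-isomorphism, so we may assume $F=F_0$.

By \eqref{grading}, the differential now has the form $\partial x=\sum c(R)a^RU^{\OO(R)}y$, where $c(R)\in\Z$ and $R$ runs over positive domains of index $1$, that is, rectangles. The equation $\partial^2=W$ says that $c$ satisfies the equations of a sign assignment. The equations for columns give $c(R)=\pm1$ when $R$ has width one. If $R\in\mathscr D(x,y)$ is wider, let $S$ be the rectangle of width one that starts at $y$ and lies in the leftmost column of $R$. The other decomposition of the hexagon $R*S$ consists of a rectangle of width one and a rectangle narrower than $R$. By induction, $c(R)=\pm1$. So $c$ is a sign assignment, and $C'\cong C(\G)$.
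\end{proof}

Now let $\G'$ be obtained from $\G$ by stabilizing at a marked square $X$. This square is replaced by a $2\times2$ block. The block consists of a new marking $O_0$, a marking $X'$ in its row $H_0$, a marking $X''$ in its column $V_0$, and a fourth square $e$. The square $e$ inherits the $O$ marking of $X$, if there is one. The squares outside $H_0\cup V_0$ correspond to the squares of $\G$, with $e$ corresponding to $X$. Put
\[Y=(H_0\cup V_0\cup e)\setminus\{X',X''\}.\]
Let $\sigma$ send the squares of $Y$ to $0$, send $X'$ and $X''$ to $X$, and send every other square to its counterpart. Then $\sigma$ preserves $H_j$ and $V_j$ for $j\geq1$, and $\sigma(H_0)=\sigma(V_0)=X$. So it is a map of coefficient systems.

\begin{prop}\label{stabilize}
$\sigma_!N(\G')\simeq N(\G)$.
\end{prop}

\begin{proof}
We have $\sigma_!N(\G')=K(C')$, where $C'$ is the curved complex on the group $F$ with basis $U_0^{-k}x$, for $k\geq0$ and $x$ a generator of $\G'$. We check the hypothesis of Lemma \ref{recognize}.

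The differential $\partial_0$ counts the rectangles supported in $Y$ that miss $O_1,\dots,O_n$. No nonzero periodic domain is supported in $Y$, since the squares outside $Y$, viewed as edges joining rows to columns, form a connected graph. Call $U_0^{-k}x$ and $U_0^{-l}y$ equivalent if some domain from $x$ to $y$ is supported in $Y$ and has coefficient $k-l$ at $O_0$. Such a domain is unique. So $F$ splits over finite equivalence classes, each of which is filtered by the sum of the coefficients outside $H_0$.

The associated graded differential counts the rectangles in $H_0$ that miss $X'$. These match the generators of $\G'$ in pairs $x\to\iota x$. If the rectangle misses $O_0$, the pair contributes no homology. If it covers $O_0$, the pair contributes $\Z$, generated by $x$. The second case occurs exactly when $x$ contains a certain endpoint $c$ of the edge between $O_0$ and $X'$: the upper endpoint if $X'$ is to the right of $O_0$, and the lower one otherwise.

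Deleting the two circles through $c$ identifies the generators containing $c$ with the generators of $\G$. A domain $D$ of $\G$ becomes a domain $D'$ of $\G'$, which has a single coefficient $k$ on the four squares around $c$. Thus $\mu(D')=\mu(D)+2k$. The domain $D'-kH_0$ has index $\mu(D)$, vanishes at $O_0$ and $X'$, agrees with $D$ at $O_1,\dots,O_n$, and is sent to $D$ by $\sigma$. By \eqref{grading}, the surviving generators have the same relative bidegrees as the generators of $\G$. Their weights are distinct, so there are no further differentials.
\end{proof}

\section{Lifting to Spectra}

For a bounded below $\Lambda$-module $N$, let $\Lift(N)$ be the space of $\M$-spectra $\NN$ equipped with an equivalence $\Z\otimes\NN\simeq N$. The following lemma is standard deformation theory.

\begin{lemma}\label{lift}
If $\RHom(N,N)\to\RHom(N^\infty,N^\infty)$ is a quasi-isomorphism, then $\Lift(N)\to\Lift(N^\infty)$ is a homotopy equivalence.
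\end{lemma}

\begin{proof}
After a shift $N$ is connective, and then so are its lifts, by the Hurewicz theorem. For a connective commutative ring spectrum $\mathsf R$ with a map to $\Z$, define $\Lift_{\mathsf R}(N)$ using diagrams of connective $\mathsf R$-modules. Write $\Sph_k=\tau_{\leq k}\Sph$ and $\pi_k=\pi_k\Sph$. We use three facts.
\begin{enumerate}
\item For $k\geq1$, the ring $\Sph_k$ is a pullback $\Sph_{k-1}\times_{\Z\oplus\Sigma^{k+1}\pi_k}\Z$ over a trivial square-zero extension \cite[Corollary 7.4.1.28]{HA}.
\item Passing to connective modules takes a pullback of connective rings, along maps that are surjective on $\pi_0$, to a pullback of $\infty$-categories \cite[Theorem 16.2.0.2]{SAG}.
\item The $\infty$-category of connective spectra is the limit of the $\infty$-categories of connective $\Sph_k$-modules \cite[Proposition 19.2.1.5]{SAG}.
\end{enumerate}
The last two pass to diagram categories, since forming diagrams preserves limits.

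Let $P$ be a connective $\Z$-module. Applying (2) to $\Z\oplus P=\Z\times_{\Z\oplus\Sigma P}\Z$ identifies $\Lift_{\Z\oplus P}(N)$ with the space of automorphisms of $N\otimes(\Z\oplus\Sigma P)$ that reduce to the identity of $N$. This space is $\Map(N,N\otimes\Sigma P)$. So (1) and (2) exhibit $\Lift_{\Sph_k}(N)$ as the homotopy fiber over zero of a map
\[\Lift_{\Sph_{k-1}}(N)\longrightarrow\Map(N,N\otimes\Sigma^{k+2}\pi_k).\]
This is natural under localization, which commutes with change of rings and preserves connectivity. The group $\pi_k$ is finite, so $\RHom(N,N\otimes\pi_k)\simeq\RHom(N,N)\otimes\pi_k$, with derived tensor products. Hence the target is unchanged when $N$ is replaced by $N^\infty$. The lemma follows by induction on $k$ and by (3).
\end{proof}

For the rest of this section, $Z$ is either the set of all squares or a commutation set.

\begin{lemma}\label{groupoid}
The category $\I^\infty$ is an $\infty$-groupoid equivalent to $\CP^\infty$, and $\I^\infty_{\{1\}}$ is a contractible $\infty$-groupoid. Restriction from all squares to a commutation set induces an equivalence on $\I^\infty$, and so does the stabilization map $\sigma$.
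\end{lemma}

\begin{proof}
The monomials $t_j=a^{h_j-v_j}$ satisfy only the relation $t_1\cdots t_n=1$. The weight $0$ part of $\Lambda^\infty$ is the Koszul complex of $t_1-1,\dots,t_n-1$ over $\Z[t_2^{\pm1},\dots,t_n^{\pm1}]$. Without $\epsilon_1$ it has the homology of a point, and with $\epsilon_1$ it has the homology of a circle. Connected topological monoids are simple spaces, so the weight $0$ parts of $\M^\infty_{\{1\}}$ and $\M^\infty$ are equivalent to a point and a circle. Every weight contains an invertible element, and the first sentence follows.

The circle is represented by a concatenation of translates of all the paths $\gamma_j$. Both maps in the statement take such a loop to another one.
\end{proof}

\begin{lemma}\label{constant}
$N_Z(\G)^\infty$ is a shift of the constant local system $\Z$ on $\CP^\infty$.
\end{lemma}

\begin{proof}
Since $\CP^\infty$ is simply connected, it suffices to show that the homology in one weight is $\Z$. By Lemma \ref{groupoid} and Propositions \ref{commute} and \ref{stabilize}, this homology is independent of $Z$ and unchanged by grid moves. The module $N(\G)$ does not involve the $X$ markings, so we may place each $X$ immediately to the right of an $O$. This gives a diagram of the unknot, so we may assume $n=2$.

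Let $b$ and $c$ be the variables of the two squares without an $O$. With $U_1=U_2=0$, the only differential is $\partial y=\pm(b-c)x$. By Lemma \ref{koszul}(1), the homology in one weight is that of multiplication by $t-1$ on $\Z[t^{\pm1}]$, where $t=b/c$. This is $\Z$.
\end{proof}

\begin{definition}
An $\M$-spectrum $\NN$ is normalized if $\NN^\infty$ is equivalent to a constant diagram whose value is a sphere.
\end{definition}

\begin{theorem}\label{rigid}
\begin{enumerate}
\item $\Lift(N_Z(\G))$ is equivalent to the space of oriented stable spherical fibrations over $\CP^\infty$.
\item Up to equivalence, there is exactly one normalized $\M$-spectrum whose chains are $N_Z(\G)$.
\item Up to equivalence, there is exactly one $\M_{\{1\}}$-spectrum whose chains are $K(C(\G)/U_1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $E^\infty/uE^\infty=\End(C(\G)[a^{-1}]/U_1)$. By Lemma \ref{koszul}, this computes the endomorphisms of the restriction of $N(\G)^\infty$ to $\I^\infty_{\{1\}}$. By Lemmas \ref{groupoid} and \ref{constant}, its cohomology is $\Z$, generated by the identity. Proposition \ref{positive} now shows that both maps
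\begin{equation}\label{quotients}
E/uE\longrightarrow E^\infty/uE^\infty\longleftarrow\widehat E
\end{equation}
are quasi-isomorphisms. The first of them shows that $u$ acts invertibly on the cohomology of the cone of $E\to E^\infty$. That cone vanishes in very negative degrees by \eqref{grading}, so it is acyclic. By Proposition \ref{relax}, $E_Z\to E^\infty$ is a quasi-isomorphism as well.

By \eqref{ends} and Lemmas \ref{koszul}(2) and \ref{lift}, we get $\Lift(N_Z(\G))\simeq\Lift(N_Z(\G)^\infty)$. A bounded below spectrum with homology $\Z$ is a sphere. So by Lemma \ref{constant}, a lift of $N_Z(\G)^\infty$ is an oriented stable spherical fibration over $\CP^\infty$. This proves (1).

The trivial fibration gives existence in (2). Its two orientations are exchanged by the automorphism $-1$. So all normalized lifts lie in one component of $\Lift(N_Z(\G))$, which gives uniqueness.

For (3), apply Lemma \ref{lift} using the second map of \eqref{quotients}. Since $\I^\infty_{\{1\}}$ is contractible, the space of lifts is the space of oriented spheres of a fixed dimension, which is connected.
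\end{proof}

We write $\NN(\G)$ for the normalized $\M$-spectrum with chains $N(\G)$. It does not depend on the sign assignment.

\section{The Link Invariant}

Take $Z$ to be the set of $X$ squares. Then $v_j$ and $h_j$ are the $X$ markings before and after $O_j$ along the link. Regard $L$ as an oriented graph with a vertex for each $X$ and an edge for each $O$. The monoid of this coefficient system is
\[\SP(L)=\coprod_{k\geq0}\Sym^k(L),\]
and its grading group is $\Z^\ell$. Omitting the indices in $T$ gives $\SP(L_T)$, where $L_T$ is $L$ with the corresponding open edges removed. Let $\lambda:\M\to\SP(L)$ be restriction from all squares to the $X$ squares. Let $\kappa:\SP(L_T)\to\N^\ell$ count the points on each component of $L$. Note that an $\N^\ell$-spectrum is the same as a bounded below filtered spectrum.

\begin{definition}
Put $\X(\G)=\lambda_!\NN(\G)$, and
\[\X_T(\G)=\kappa_!\big(\X(\G)|_{\SP(L_T)}\big),\qquad\X^+(\G)=\X_\emptyset(\G).\]
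\end{definition}

\begin{proof}[Proof of Theorem \ref{exist}]
By Lemma \ref{koszul}(1), the chains of $\X_T(\G)$ are $\Z[\N^\ell]\otimes_{\Lambda_T}K(C_Z(\G)/U_T)$. This is a complex $P_*$ of free $\Z[\N^\ell]$-modules on the generators of $\GC^+_T$. By \eqref{grading}, the weight of a generator is its Alexander multigrading. So the weight $h$ part of $P_*$ is $\F_h\GC^+_T$, and $\N^\ell$ acts by the inclusions.

Suppose $P_*$ starts in degree $d$. By the Hurewicz theorem, $P_d\to P_*$ is realized by a map from a wedge of filtered $d$-spheres to $\X_T(\G)$. The cofiber has chains $P_{>d}$, and we repeat the process with it. The fibers of the maps from $\X_T(\G)$ to the successive cofibers are the skeleta of a filtered CW structure with cellular complex $\GC^+_T$.

Finally, forgetting the filtration on $\X^+(\G)$ gives the colimit of $\NN(\G)$ over $\I$. This equals the colimit of the constant diagram $\NN(\G)^\infty$ over $\I^\infty\simeq\CP^\infty$, which is a suspension of $\CP^\infty_+$.
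\end{proof}

We now fix the gradings. When $T$ has one marking on each component, the associated graded homology of $\GC^+_T$ is $\widehat{\mathit{HFL}}(L)$ up to shift \cite{MS}. We choose the shift for which it has its usual absolute gradings. The weights then lie in a translate of $\Z^\ell$, which we suppress from the notation.

A homotopy between two maps of spaces induces a homotopy through homomorphisms on $\SP$. So we may identify the monoids $\SP(L)$ of two diagrams by any map that respects the components and has degree one on each.

\begin{theorem}\label{master}
Up to equivalence, the $\SP(L)$-spectrum $\X(\G)$ depends only on $L$. The filtered spectrum $\X_T(\G)$ depends only on $L$ and the number of markings of $T$ on each component.
\end{theorem}

\begin{proof}
Suppose $\G$ and $\G'$ differ by a commutation, and extend $\NN(\G)$ and $\NN(\G')$ to the monoid of the commutation set. Both extensions are normalized, by Lemma \ref{groupoid}. Their chains agree by Proposition \ref{commute}, so they are equivalent by Theorem \ref{rigid}(2). The commutation set contains the $X$ squares, so $\lambda$ factors through this monoid. Hence $\X(\G)\simeq\X(\G')$.

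Suppose $\G'$ is a stabilization of $\G$. In the same way, Proposition \ref{stabilize} gives $\sigma_!\NN(\G')\simeq\NN(\G)$. The composite $\lambda\sigma$ is the map $\lambda$ of $\G'$, followed by the map that collapses the edge of $O_0$. This collapse has degree one on each component, so again $\X(\G)\simeq\X(\G')$.

Replace each contractible component of $L_T$ by a point. The resulting map to $L$ is determined up to homotopy by the number of edges removed from each component. This gives the statement about $\X_T(\G)$.

So far the equivalences hold up to an overall shift. That shift preserves the multigraded vector space $\widehat{\mathit{HFL}}(L;\Z/2)$, which is nonzero and finite-dimensional. Hence the shift is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant}]
Take $T=\emptyset$ in Theorem \ref{master}.
\end{proof}

\section{The Manolescu-Sarkar Spectrum}

We need only the following properties of the framed flow category constructed in \cite[Sections 9, 12 and 14]{MS}. The description of the strata is also recalled in \cite[Section 2]{T2}.

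\begin{enumerate}
\item The objects are the generators of $\GC^+_{\{1\}}$. The moduli space from $U^{-k}x$ to $U^{-l}y$ is the union of compact pieces $\overline{\mathcal M}_0(D)$, over the finitely many positive $D\in\mathscr D(x,y)$ with $\OO(D)=k-l$. Composition takes $\overline{\mathcal M}_0(D)\times\overline{\mathcal M}_0(D')$ into $\overline{\mathcal M}_0(D*D')$.
\item Different pieces are glued along strata in which rows or columns have bubbled off. Thus if $\overline{\mathcal M}_0(D)$ meets $\overline{\mathcal M}_0(D')$, then $D=D_0+\Pi$ and $D'=D_0+\Pi'$, where $D_0$ is positive and $\Pi,\Pi'$ are sums of rows and columns with $\OO(\Pi)=\OO(\Pi')$.
\item The piece of a rectangle is a point, framed according to a sign assignment.
\end{enumerate}

Their spectrum is built from this category, one skeleton at a time, as in \cite{CJS} and \cite[Section 3]{LS}. It has a cell $\mathcal C(b)$ for each object $b$, filtered by $A(b)$. The boundary of $\mathcal C(b)$ contains a copy of $\mathcal C(b')\times\overline{\mathcal M}(b,b')$ for each $b'$. The attaching map projects this copy to $\mathcal C(b')$, and sends the rest of the boundary to the basepoint. For $T\ni1$, let $\X_T^{MS}$ be the subcomplex on the generators of $\GC^+_T$. This includes the hat and tilde versions.

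\begin{prop}\label{compare}
For every $T\ni1$ there is an equivalence of filtered spectra $\X^{MS}_T\simeq\X_T(\G)$.
\end{prop}

\begin{proof}
Use the coefficient system of all squares. Let $\Q_T=\pi_0\M_T$, the monoid of nonnegative combinations of squares modulo the relations $H_j=V_j$ for $j\notin T$.

We first show that $\Lambda_T\to\Z[\Q_T]$ is a quasi-isomorphism. Filter $\Lambda_T$ by giving filtration $1$ to each $\epsilon_j$ and to the variables of the column $V_1$, and filtration $0$ to the other variables. Since $1\in T$, the associated graded differential is $d\epsilon_j=a^{H_j}$. These monomials involve disjoint sets of variables, so they form a regular sequence. Hence $\Lambda_T$ has homology only in degree $0$, as claimed. It follows that $\Sph[\M_T]\simeq\Sph[\Q_T]$, so we may identify $\M_T$-spectra with $\Q_T$-spectra.

Consider the moduli spaces between generators of $\GC^+_T$. Their domains miss $O_j$ for $j\in T$. Label the points of $\overline{\mathcal M}_0(D)$ by the class of $D$ in $\Q_T$. By (1) and (2), the label is well defined, locally constant, and additive under composition.

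Build a CW spectrum $\Y_T$ with a cell $\mathcal C(b)\times\{q\}$ for each generator $b$ of $\GC^+_T$ and each $q\in\Q_T$. We use the same attaching maps, except that the part of $\mathcal C(b')\times\overline{\mathcal M}(b,b')\times\{q\}$ with label $q'$ is sent to $\mathcal C(b')\times\{q+q'\}$. These prescriptions agree on overlaps because labels are additive. Give a cell the sum of the weights of $b$ and $q$. By \eqref{grading}, $\Y_T$ is then a $\Q_T$-spectrum built from free cells. Its extension along $\Q_T\to\N^\ell$ is $\X^{MS}_T$. By (3), its cellular chains are
\[\Z[\Q_T]\otimes_{\Lambda_T}K(C(\G)/U_T)\simeq K(C(\G)/U_T).\]

By Lemma \ref{koszul}(1), the restriction of $\NN(\G)$ to $\M_{\{1\}}$ has the same chains as $\Y_{\{1\}}$. So the two are equivalent, by Theorem \ref{rigid}(3). For general $T$, the homomorphism $\Q_T\to\Q_{\{1\}}$ gives a cellular map of $\Q_T$-spectra $\Y_T\to\Y_{\{1\}}$. It is a homology isomorphism by Lemma \ref{koszul}(1), and hence an equivalence. Therefore
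\[\Y_T\simeq\NN(\G)|_{\M_T}.\]
Finally, the natural map $\lambda_!(\NN(\G)|_{\M_T})\to\X(\G)|_{\SP(L_T)}$ is an equivalence, since on chains it is the map of Lemma \ref{koszul}(1) for the set of $X$ squares. Applying $\kappa_!$ gives $\X^{MS}_T\simeq\X_T(\G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{msconj}]
Combine Proposition \ref{compare} with Theorem \ref{master}, first for $T=\{1\}$ and then for a set $T$ with one marking on each component.
\end{proof}

\section{Steenrod Squares and an Example}

\begin{proof}[Proof of Theorem \ref{cartan}]
The spectrum $\F_h\X^+(\G)$ is the colimit of $\NN(\G)$ over the full subcategory of $\I$ on the weights whose image in $\Z^\ell$ is at most $h$. The diagonal of this subcategory, together with its map to $\I^\infty\simeq\CP^\infty$, gives a map
\[\F_h\X^+(\G)\longrightarrow\CP^\infty_+\wedge\F_h\X^+(\G).\]
So a generator $c\in H^2(\CP^\infty;\Z)$ acts on cohomology, and this action obeys the Cartan formula.

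On chains, the action comes from tensoring $N(\G)$ with the map of constant diagrams $c:\Z\to\Sigma^2\Z$. This gives a class in $H^2(E)$. By Lemma \ref{constant}, its image generates $H^2(E^\infty)=H^2(\CP^\infty)$. So the class generates $H^2(E)$, and it is $\pm u$ by Proposition \ref{positive}. The element $u$ acts on $\F_h\GC^+$ as $U_1$, and the numbering of the $O$ markings is arbitrary. Hence $U^*$ is multiplication by $c$ modulo $2$, and the formula follows from $Sq(c)=c+c^2$.
\end{proof}

We end with the $2\times2$ diagram of the unknot. Its generators $x$ and $y$ satisfy $\partial x=\pm(U_1-U_2)y$ and $\partial y=0$, with $\deg x=A(x)=0$ and $A(y)=1$. The complex $\GC^+_{\{1\}}$ is filtered homotopy equivalent to $\Z$. So $\X_{\{1\}}(\G)$ is a single cell, in agreement with the $1\times1$ diagram that is also allowed in \cite{MS}.

For the full grid and $h\geq0$, the homology of $\F_h\GC^+$ has basis $\sum_{|k|=i}U^{-k}x$ for $0\leq i\leq h$. Thus $\F_h\X^+(\G)\to\Sigma^\infty\CP^\infty_+$ is an isomorphism on homology through degree $2h$, and its source has no homology above that degree. By cellular approximation,
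\[\F_h\X^+(\G)\simeq\Sigma^\infty\CP^h_+.\]

In particular, on the unfiltered cohomology, $Sq^2:H^{2i}\to H^{2i+2}$ is multiplication by $i$. Any other lift in Theorem \ref{rigid}(1) gives a Thom spectrum over $\CP^\infty$, on which $Sq^2$ is multiplication by $i+w_2$. The two operations found for this diagram in \cite[Section 10]{T2} do not depend on $i$, so neither comes from a lift of $N(\G)$.

\end{document}
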